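\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fF}{\mathfrak F}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\tree}{tree}
\DeclareMathOperator{\diam}{diam}

\begin{document}

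\title[AFEM with optimality constants close to one]
{Adaptive Finite Element Methods with Optimality Constants Arbitrarily Close to One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we solve the mesh optimization problem for conforming bisection meshes up to a factor $1+\varepsilon$. The setting is a second order linear elliptic equation, possibly nonsymmetric, with right-hand side in $L_2$, discretized by Lagrange elements of any degree in any dimension $d\ge2$. For each $\varepsilon>0$ we construct an adaptive algorithm that meets a given tolerance for the total error with at most $1+\varepsilon$ times the least possible number of elements, plus a logarithmic term. Its work is optimal up to a logarithm in general, and of optimal order on every algebraic approximation class. Earlier optimality theorems lose a fixed constant factor. We first combine the duality-based quasi-orthogonality used by Holst and Pollock with a multilevel analogue, and show that the Galerkin error is, to any prescribed relative accuracy, a sum of local functions of the mesh. We then minimize this sum by dynamic programming. We include consequences for the energy error alone and for goal functionals.
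\end{abstract}

\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}\label{sec:intro}

In this article we show that the constant factors in the optimality theory of adaptive finite element methods (AFEM) can be brought as close to one as desired. We work with the problem
\begin{equation}\label{strong}
-\nabla\cdot(A\nabla u)+b\cdot\nabla u+cu=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
on a Lipschitz polyhedron $\Omega\subset\R^d$, $d\ge2$. Its weak solution $u\in H_0^1(\Omega)$ satisfies
\begin{equation}\label{weak}
a(u,v):=\int_\Omega A\nabla u\cdot\nabla v+(b\cdot\nabla u)v+cuv\,dx=\int_\Omega fv\,dx=:f(v)
\end{equation}
for all $v\in H_0^1(\Omega)$. Let $\T$ be the set of conforming meshes obtained by bisection from an initial mesh, and let $E(\cS)$ be the error of the Galerkin solution on $\cS\in\T$. The \emph{mesh optimization problem} asks for a mesh that attains
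\begin{equation}\label{defN}
N(\tau):=\min\{\#\cS:\ \cS\in\T,\ E(\cS)\le\tau\}.
\end{equation}
There are exponentially many candidates, and the error depends on each of them through a global linear system.

Problems of this kind go back to the beginnings of adaptivity. Babu\v ska and Rheinboldt~\cite{BR79} characterized asymptotically optimal meshes in one dimension. In higher dimensions the usual approach replaces the error by a continuous density model~\cite{BaRa03,MSST06}, and sharp constants are known for the interpolation of a given smooth function~\cite{Mi10}. The regularity-free theory of AFEM solves \eqref{defN} up to constants. Binev, Dahmen and DeVore~\cite{BDD04} did so with a coarsening step. Optimal rates without coarsening were proved in~\cite{St07,CKNS08,CFPP14}, and for goal functionals in~\cite{FPZ16}. They have recently been obtained for every D\"orfler parameter by Diening and Storn~\cite{DS26}, and for maximum marking by Li~\cite{Li26}. The strongest notion is the instance optimality of~\cite{BDD04,DKS16,IP21}: the computed mesh $\cT$ satisfies $E(\cT)\le C_1E(\cS)$ whenever $\cS$ has $C_2$ times fewer new elements. The constants $C_1$ and $C_2$ collect the losses from error estimation, marking and mesh closure.

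More is known when the error is a sum of given contributions of single elements. Optimal trees can then be found by pruning~\cite{CLG89}, and near-best trees by the algorithms of~\cite{BD04,Bi18} or, with conformity, of~\cite{BFV23}. The Galerkin error is equivalent to such a sum~\cite{Ve16}, but again only up to a constant. To our knowledge it has remained open whether any algorithm of polynomial cost can bring both $C_1$ and $C_2$ close to one.

We answer this question affirmatively. For each $\varepsilon>0$ we compute a mesh $\cT\in\T$ with
\begin{equation}\label{intro_main}
E(\cT)\le\tau,\qquad \#\cT\le(1+\varepsilon)N(\tau)+C_\varepsilon L(\tau),\qquad L(\tau):=\log(2+\|f\|/\tau),
\end{equation}
in at most $C_\varepsilon N(\tau)L(\tau)$ operations (Theorem~\ref{thm:main}). If $N(\tau)=O(\tau^{-1/s})$, the work is $O(\tau^{-1/s})$. The constant $C_\varepsilon$ does not depend on $f$ or $\tau$, and no regularity of $u$ is assumed.

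Our starting point is the analysis of Holst and Pollock~\cite{HP16}, which builds on~\cite{MN05,CKNS08}. They use duality to replace the missing Pythagoras identity for \eqref{weak} by a quasi-orthogonality estimate, and derive contraction from it. The constant in that estimate tends to one as the mesh is refined, which makes it suitable for a theory with sharp constants. Our argument has three parts.
\begin{enumerate}
\item[1)] Quasi-orthogonality and contraction (\S\ref{sub:qo}, \S\ref{sub:contr}). Up to a factor $1+\delta$, the Galerkin error is the distance from the finite element space to a computable function.
\item[2)] Localization (\S\ref{sub:loc}). Up to a factor $1+\delta$, the square of this distance is a sum of terms, each depending on a bounded number of bisections. The proof uses quasi-orthogonality between generations.
\item[3)] Decoupling (\S\ref{sub:coarsen}). If a small, suitably placed set of bisections is carried out whenever conformity allows, the remaining choices interact only along a tree.
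\end{enumerate}
The second part uses multilevel splittings~\cite{BPX90,Os94,CNX12}, matrix truncation as in~\cite{CDD01}, and the idea of deducing locality from a convergent iteration~\cite{KY16}. The third adapts the shifting technique of Baker~\cite{Ba94} and Arora~\cite{Ar98}.

Two notions of error appear. The \emph{total error} $E$ includes data oscillation with an arbitrary fixed positive weight. It equals the \emph{energy error} for piecewise polynomial data. Corollary~\ref{cor:energy} removes the oscillation from the benchmark in general circumstances; for linear elements it needs no smoothness of $f\in L_2(\Omega)$.

Throughout, $\|\cdot\|$ is the $L_2(\Omega)$ norm. Constants $C$, and those hidden in $\lesssim$ and $\simeq$, depend only on the initial mesh, the coefficients, and the parameters $p,r,\kappa$ introduced below. Further dependences are shown by subscripts.

{\bf\em Outline of the paper.} In \S\ref{sec:setup} we describe the problem class, the meshes and the adaptive loop. In \S\ref{sec:thms} we prove contraction and localization. In \S\ref{sec:complexity} we construct the coarsening procedure and prove \eqref{intro_main}. We discuss the limits of the result in \S\ref{sec:conc}. The appendix contains a multilevel splitting.

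\section{Problem class, discretization, adaptive algorithm}\label{sec:setup}

\subsection{Problem class, spaces and norms}

Fix a conforming simplicial mesh $\cT_0$ of $\Omega$ and a polynomial degree $p\ge1$.

\begin{assumption}[Problem data]\label{ass:data}
The coefficients $A,b,c$ are piecewise polynomial on $\cT_0$. The matrix $A$ is symmetric and uniformly positive definite, $b$ is divergence-free in $\Omega$, $c\ge0$, and $f\in L_2(\Omega)$.
\end{assumption}

We count exact arithmetic operations and comparisons. The integrals over a simplex of $f^2$, and of $f$ times a polynomial of fixed degree, are assumed available at unit cost.

The energy inner product and norm are
\[
\ip vw:=\int_\Omega A\nabla v\cdot\nabla w+cvw\,dx,\qquad \en v^2:=\ip vv=a(v,v)\simeq\|\nabla v\|^2 .
\]
Distances between functions are measured in this norm.

\subsection{Bisection meshes}

We use newest vertex bisection and its generalization to $d$ dimensions.

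\begin{assumption}[Initial mesh]\label{ass:mesh}
The mesh $\cT_0$ satisfies the matching condition of~\cite{St08}.
\end{assumption}

Assumptions~\ref{ass:data} and~\ref{ass:mesh} are in force from now on. Let $\fF$ be the binary forest of all descendants of $\cT_0$. We need two facts from~\cite{St08}: the simplices of $\fF$ are uniformly shape regular, and those of generation $j$ form a conforming mesh $\cU_j$. Put $h_j:=2^{-j/d}$ and $h_T:=|T|^{1/d}$. For $T\in\cU_j$ we have $h_T\simeq h_j$ and $\diam T\le C_0h_j$. Intersecting elements of a mesh in $\T$ differ in generation by at most a constant $j_*$.

For $\cS\in\T$ let $B(\cS)\subset\fF$ be the set of simplices that were bisected to produce $\cS$, and let $\tree(\cS):=B(\cS)\cup\cS$. Thus $\#\cS=\#\cT_0+\#B(\cS)$. We write $\cS\le\cS'$ if $B(\cS)\subset B(\cS')$.

Since $\cU_{j+1}$ is conforming, the refinement edge of $T\in\cU_j$ is the refinement edge of every simplex of $\cU_j$ containing it. These simplices form a \emph{patch} $\pi$ of generation $j$. Write $x_\pi$ for the midpoint of the edge, and $h_\pi:=h_j$. The \emph{parents} of $\pi$ are the patches that contain the parent of a simplex of $\pi$. A set of patches is \emph{closed} if it contains all parents of its members. For $d=2$ the next lemma is the description of meshes by populations in~\cite{DKS16}.

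\begin{lemma}[Meshes as sets of patches]\label{lem:patch}
The sets $B(\cS)$, $\cS\in\T$, are exactly the unions of finite closed sets of patches.
\end{lemma}

\begin{proof}
If one simplex of $\pi$ lies in $B(\cS)$, then $x_\pi$ is a vertex of $\cS$. A simplex of $\pi$ outside $B(\cS)$ would lie in an element of $\cS$ on which $x_\pi$ is a hanging vertex. So $B(\cS)$ is a union of patches, and they form a closed set because $B(\cS)$ contains the ancestors of its members.

Conversely, bisect the patches of a finite closed set in order of generation. When the turn of $\pi$ comes, its simplices belong to the current mesh and cover a neighborhood of $x_\pi$ in $\overline\Omega$. They are therefore all the elements containing their refinement edge, and conformity is preserved.
\end{proof}

Union and intersection of the sets $B(\cdot)$ thus define meshes $\cS\vee\cS'$ and $\cS\wedge\cS'$ in $\T$. Each of their elements belongs to $\cS$ or to $\cS'$.

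If $\pi'$ is a parent of $\pi$, then $|x_\pi-x_{\pi'}|\le C_0h_{\pi'}$. Hence for $R\ge R_0:=C_0/(1-2^{-1/d})$ and every set $Z\subset\R^d$,
\begin{equation}\label{cone}
\dist(x_\pi,Z)\le Rh_\pi\quad\Longrightarrow\quad\dist(x_{\pi'},Z)\le Rh_{\pi'} .
\end{equation}
Let $\cB\subset\fF$ be finite and contain the ancestors of its members. Consider the patches $\pi$ with $\dist(x_\pi,T)\le R_0h_\pi$ for some $T\in\cB$ of the same generation. By \eqref{cone} they form a closed set, and so define a mesh $\cB^+$. We have $\#B(\cB^+)\lesssim\#\cB$, and $B(\cB^+)$ contains every simplex that intersects a member of $\cB$ of its own generation. Put $\cS^+:=\tree(\cS)^+$, and let $\cS^{+k}$ be the $k$-fold iterate. Then $\#\cS^{+k}\le C^k\#\cS$, and $\cS^{+k}$ can be built, generation by generation, in $C_k\#\cS$ operations.

Make $\fF$ a graph of bounded degree by joining each simplex to its children and to the simplices of its own generation that it intersects. Two simplices are \emph{$K$-close} if their distance in this graph is at most $K$. By construction,
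\begin{equation}\label{plusK}
\tree(\cS^{+K})\text{ contains every simplex that is $K$-close to a member of }\tree(\cS).
\end{equation}

\subsection{Finite element approximation}

Let $\V(\cS)\subset H_0^1(\Omega)$ consist of the continuous piecewise polynomials of degree at most $p$. Let $u_\cS\in\V(\cS)$ be the Galerkin solution of \eqref{weak}, and let $P_\cS$ be the $\ip\cdot\cdot$-orthogonal projection onto $\V(\cS)$.

Write $\cL$ for the operator in \eqref{strong}. Fix $r\ge0$ such that $\cL$ maps $\PP_p$ into $\PP_r$ on each element of $\cT_0$, and fix any $\kappa>0$. Define
\[
\osc(T):=h_T\min_{q\in\PP_r}\|f-q\|_{L_2(T)},\qquad\osc(\cS)^2:=\sum_{T\in\cS}\osc(T)^2,
\]
\[
E(\cS)^2:=\en{u-u_\cS}^2+\kappa^2\osc(\cS)^2,\qquad D_w(\cS)^2:=\en{w-P_\cS w}^2+\kappa^2\osc(\cS)^2,
\]
for $w\in H_0^1(\Omega)$. The quantities $\osc$ and $D_w$ do not increase under refinement. Moreover $D_u\le E$ and $|D_u-D_w|\le\en{u-w}$. There is a constant $C_\ast$ such that $\en u$ and all $E(\cS)$ are at most $C_\ast\|f\|$.

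Define $I_\cS w\in\V(\cS)$ by projecting $w$ onto $\PP_p$ in $L_2(T)$ for each $T\in\cS$, and averaging the resulting values at each interior Lagrange node. This is a projection with the usual stability and first order approximation properties~\cite{EG17}. Applied to $w-P_\cS w$, they give
\begin{equation}\label{interp}
\sum_{T\in\cS}h_T^{-2}\|w-I_\cS w\|_{L_2(T)}^2+\en{w-I_\cS w}^2\lesssim\en{w-P_\cS w}^2 .
\end{equation}

Let $\Phi_j$ be the Lagrange basis of $\V(\cU_j)$ multiplied by $h_j^{1-d/2}$. The \emph{simplices of} $\varphi\in\Phi_j$ are the elements of $\cU_j$ in its support. Let $\Phi(\cS)$ consist of those $\varphi$ in the disjoint union of the $\Phi_j$ whose simplices all belong to $\tree(\cS)$. These functions lie in $\V(\cS)$, and there are $\lesssim\#\cS$ of them.

\subsection{The adaptive algorithm}\label{sub:alg}

As in~\cite{BDD04}, the algorithm alternates refinement and coarsening while halving the tolerance:
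\begin{equation}\label{loop}
\text{REFINE}\ \to\ \text{SOLVE}\ \to\ \text{ESTIMATE}\ \to\ \text{COARSEN}.
\end{equation}
It has one free parameter $\delta\in(0,1/11]$. The integers $j_0,k,K$, the number of solver steps, and a number $\delta'\le\delta$ will be chosen in terms of $\delta$, independently of $f$ and $\tau$.

Given $\tau$, let $J\ge1$ be minimal with $2^{J-1}\tau\ge C_\ast\|f\|$, and put $\tau_i:=2^{J-i}\tau$. Start from $\cT_1:=\cU_{j_0}$ and $v_1:=0$. For $i=2,\dots,J$ perform the following procedures, and return $\cT_J$.

{\bf\em Procedure REFINE.} Set $\cT':=\cT_{i-1}^{+k}$.

{\bf\em Procedure SOLVE.} Starting from $v_{i-1}$, perform a fixed number of steps of the multilevel iteration
\begin{equation}\label{solver}
v\ \leftarrow\ v+\omega\sum_{\varphi\in\Phi(\cT')}\big(f(\varphi)-a(v,\varphi)\big)\varphi,
\end{equation}
with a fixed small $\omega>0$. Call the result $w\in\V(\cT')$.

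{\bf\em Procedure ESTIMATE.} Set $\cT^\ast:=(\cT')^{+K}$. For each $T\in\tree(\cT^\ast)$ compute $\osc(T)$ and the \emph{moments} of $w$ on $T$. By these we mean the energy of $w$ on $T$ and the integrals over $T$ of $w$ and $\nabla w$ against polynomials up to a fixed, sufficiently large degree. Since the moments on a simplex are sums of those on its children, this takes $\lesssim\#\cT^\ast$ operations.

{\bf\em Procedure COARSEN.} Compute $\cS\le\cT^\ast$ by Theorem~\ref{thm:coarsen} with threshold $t:=(1+\delta)^7\tau_i^2$. Set $\cT_i:=\cS\vee\cU_{j_0}$ and $v_i:=I_{\cT_i}w$.

\section{Contraction and localization theorems}\label{sec:thms}

The results of \S\ref{sub:qo} and \S\ref{sub:contr} are versions of those in~\cite{HP16}, and those of \S\ref{sub:gen} are standard in multilevel theory. We prove them in the forms we need. The new results of this section are in \S\ref{sub:loc} and \S\ref{sub:cont}.

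\subsection{Quasi-orthogonality}\label{sub:qo}

Following Schatz and Wang~\cite{SW96}, we use compactness in place of elliptic regularity.

\begin{lemma}[Quasi-orthogonality]\label{lem:qo}
For large $j$ there are numbers $\Lambda_j\downarrow1$, independent of $f$, such that for all $\cS\ge\cU_j$ and $v\in\V(\cS)$,
\begin{equation}\label{qo}
\en{u-u_\cS}^2+\en{u_\cS-v}^2\le\Lambda_j\en{u-v}^2 .
\end{equation}
In particular $E(\cS)^2\le\Lambda_jD_u(\cS)^2$.
\end{lemma}

\begin{proof}
For $\rho\in L_2(\Omega)$ let $\zeta_\rho\in H_0^1(\Omega)$ solve $a(v,\zeta_\rho)=\int_\Omega\rho v$ for all $v\in H_0^1(\Omega)$. The set $\{\zeta_\rho:\|\rho\|\le1\}$ is precompact in $H_0^1(\Omega)$, so $\vartheta_j:=\sup_{\|\rho\|\le1}\dist(\zeta_\rho,\V(\cU_j))$ decreases to zero. With $e:=u-u_\cS$, Galerkin orthogonality gives $\int_\Omega\rho e=a(e,\zeta_\rho-P_\cS\zeta_\rho)$. Therefore
\begin{equation}\label{dual}
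\|e\|\lesssim\vartheta_j\en e .
\end{equation}
For $\chi\in\V(\cS)$ we have $a(e,\chi)=0$, and since $b$ is divergence-free,
\[
|\ip e\chi|=\Big|\int_\Omega(b\cdot\nabla\chi)\,e\Big|\le C\vartheta_j\en e\,\en\chi .
\]
Hence $\en{e+\chi}^2\ge(1-C\vartheta_j)(\en e^2+\en\chi^2)$. Take $\chi=u_\cS-v$.
\end{proof}

\subsection{Contraction}\label{sub:contr}

\begin{theorem}[Contraction]\label{thm:contr}
There are $j_1$ and $\alpha<1$ with the following property. If $\cU_{j_1}\le\cS_0\le\cS_1\le\cdots$ and $\cS_k\subset B(\cS_{k+1})$ for all $k$, then $E(\cS_k)\lesssim\alpha^kE(\cS_0)$.
\end{theorem}

\begin{proof}
Write $u_k:=u_{\cS_k}$ and $e_k:=\en{u-u_k}$, and let
\[
\eta_k^2:=\sum_{T\in\cS_k}h_T^2\|f-\cL u_k\|_{L_2(T)}^2+h_T\|[A\nabla u_k\cdot n]\|_{L_2(\partial T\cap\Omega)}^2
\]
be the residual estimator. We use its standard properties~\cite{CKNS08,HP16}: the upper bound $e_k^2\le C'\eta_k^2$, the equivalence $\eta_k\simeq E(\cS_k)$, and, since every element is bisected, the reduction
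\[
\eta_{k+1}^2\le q\eta_k^2+\gamma^{-1}\en{u_{k+1}-u_k}^2
\]
with constants $q<1$ and $\gamma>0$. Adding $\gamma$ times this inequality to \eqref{qo} gives
\[
e_{k+1}^2+\gamma\eta_{k+1}^2\le\Lambda_{j_1}e_k^2+q\gamma\eta_k^2\le\Big(\Lambda_{j_1}-\frac{\gamma(1-q)}{2C'}\Big)e_k^2+\frac{1+q}2\,\gamma\eta_k^2 .
\]
For large $j_1$ both factors are below one.
\end{proof}

\subsection{Quasi-orthogonality between generations}\label{sub:gen}

Put $\|y\|_j:=\|\nabla y\|+h_j^{-1}\|y\|$. If $y$ is a combination of $\Phi_j$, then $\|y\|_j$ is equivalent to the Euclidean norm of its coefficients. As in Lemma~\ref{lem:qo}, smallness in $L_2$ implies near orthogonality.

\begin{lemma}[Separated generations]\label{lem:scs}
For $i\le j$ and $y\in H_0^1(\Omega)$,
\begin{equation}\label{scs}
\Big(\sum_{\varphi\in\Phi_i}\ip y\varphi^2\Big)^{1/2}\lesssim2^{-(j-i)/2d}\,\|y\|_j .
\end{equation}
\end{lemma}

\begin{proof}
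Let $v\in\V(\cU_i)$. Integrate by parts on each $T\in\cU_i$. Use inverse estimates for $v$ and the trace inequality $\|y\|_{L_2(\partial T)}^2\lesssim h_i^{-1}\|y\|_{L_2(T)}^2+\|y\|_{L_2(T)}\|\nabla y\|_{L_2(T)}$ to obtain
\[
|\ip yv|\lesssim\|v\|_i\big(h_i^{-1}\|y\|+h_i^{-1/2}\|y\|^{1/2}\|\nabla y\|^{1/2}\big)\lesssim(h_j/h_i)^{1/2}\|v\|_i\|y\|_j .
\]
Take the supremum over $v$ with a unit coefficient vector.
\end{proof}

\begin{lemma}[Frame bounds]\label{lem:frame}
There are constants $0<\mu_0<\mu_1$ such that for all $\cS\in\T$ and $y\in H_0^1(\Omega)$,
\begin{equation}\label{frame}
\mu_0\en{P_\cS y}^2\le\sum_{\varphi\in\Phi(\cS)}\ip y\varphi^2\le\mu_1\en{P_\cS y}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Define $\Psi:\ell_2(\Phi(\cS))\to\V(\cS)$ by $\Psi\xi:=\sum_\varphi\xi_\varphi\varphi$. By \eqref{scs}, the block of the Gram matrix $G:=\Psi^\ast\Psi$ for generations $i$ and $j$ has norm $\lesssim2^{-|i-j|/2d}$. So $\Psi$ is uniformly bounded. By Lemma~\ref{lem:split} in the appendix it has a uniformly bounded right inverse. The corresponding bounds for $\Psi^\ast$ are \eqref{frame}.
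\end{proof}

It follows that \eqref{solver} converges to $u_{\cT'}$ at a rate independent of the mesh. Indeed, it is the Richardson iteration for $a(\cdot,\cdot)$ in the inner product $\ip{(\Psi\Psi^\ast)^{-1}\cdot}\cdot$ on $\V(\cT')$. In that inner product $a$ is uniformly bounded and coercive, so the iteration contracts for small fixed $\omega$. One step takes $\lesssim\#\cT'$ operations: the residuals come from moments accumulated from the leaves upward, and the sum is evaluated from the roots downward.

\subsection{Localization of the error}\label{sub:loc}

\begin{theorem}[Localization]\label{thm:loc}
For each $\delta>0$ there is $K=K_\delta\ge1$ such that the following holds for all $w\in H_0^1(\Omega)$.
\begin{enumerate}
\item[1)] There is a functional $F(\cS)=\sum_{T\in\fF}F_T(\cS)$ on $\T$ with
\begin{equation}\label{Fequiv}
(1+\delta)^{-1}D_w(\cS)^2\le F(\cS)\le(1+\delta)D_w(\cS)^2 .
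\end{equation}
The term $F_T(\cS)$ vanishes unless $T\in\tree(\cS)$. It depends on $\cS$ only through the members of $B(\cS)$ that are $K$-close to $T$. It can be evaluated in $C_\delta$ operations from the moments of $w$ and the oscillations on the elements of $\cS$.
\item[2)] If $w\in\V(\cT')$ and $\cT^\ast=(\cT')^{+K}$, then for every $\cS\in\T$,
\begin{equation}\label{trunc}
\en{w-P_{\cS\wedge\cT^\ast}w}\le(1+\delta)\en{w-P_\cS w}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Put $y:=w-I_\cS w$ and $\Delta:=\en{w-P_\cS w}=\en{y-P_\cS y}$. Then
\begin{equation}\label{pyth}
\Delta^2=\en y^2-\ip y{P_\cS y},\qquad\en y\lesssim\Delta .
\end{equation}
The term $\en y^2$ is local, so the task is to localize $P_\cS y$.

\emph{Iteration.} Let $\beta_\varphi:=\ip y\varphi$ for $\varphi\in\Phi(\cS)$, so that $|\beta|\lesssim\Delta$. For $n\ge1$ put
\[
\xi:=\mu_1^{-1}\sum_{i=0}^{n-1}(I-\mu_1^{-1}G)^i\beta .
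\]
Then $P_\cS y-\Psi\xi=(I-\mu_1^{-1}\Psi\Psi^\ast)^nP_\cS y$, and \eqref{frame} gives
\begin{equation}\label{rich}
\en{P_\cS y-\Psi\xi}\lesssim(1-\mu_0/\mu_1)^n\Delta .
\end{equation}

\emph{Truncation.} Share the piecewise linear hat function of each vertex of $\cS$, including boundary vertices, equally among the elements containing that vertex. This gives a partition of unity $(\psi_T)_{T\in\cS}$. Let $y_T:=\psi_Ty$ and $y^{(j)}:=\sum_{\gen T=j}y_T$. By \eqref{interp} and bounded overlap, $\sum_j\|y^{(j)}\|_j^2\lesssim\Delta^2$. For $m\ge1$ define
\[
\tilde\beta_\varphi:=\sum_{T\in\cS,\ \gen T\le\gen\varphi+m}\ip{y_T}\varphi .
\]
Let $\tilde G$ arise from $G$ by deleting the entries whose generations differ by more than $m$. By \eqref{scs} and Young's convolution inequality,
\[
|\beta-\tilde\beta|\lesssim2^{-m/2d}\Delta,\qquad\|G-\tilde G\|_{\ell_2\to\ell_2}\lesssim2^{-m/2d}.
\]
Define $\tilde\xi$ like $\xi$, with $\tilde G$ and $\tilde\beta$ in place of $G$ and $\beta$. Then $|\tilde\xi|\le C_n\Delta$ and $|\xi-\tilde\xi|\le C_n2^{-m/2d}\Delta$. Also
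\[
\tilde\beta\cdot\tilde\xi-\ip y{P_\cS y}=(\tilde\beta-\beta)\cdot\tilde\xi+\ip y{\Psi\tilde\xi-P_\cS y}.
\]
Using \eqref{rich}, choose first $n$ and then $m$, in terms of $\delta$ only, so that
\begin{equation}\label{small}
\en{P_\cS y-\Psi\tilde\xi}\le\delta\Delta,\qquad|\tilde\beta\cdot\tilde\xi-\ip y{P_\cS y}|\le\frac\delta{1+\delta}\Delta^2 .
\end{equation}

\emph{Proof of 1).} Set
\[
F(\cS):=\en y^2+\kappa^2\osc(\cS)^2-\sum_{\varphi\in\Phi(\cS)}\tilde\beta_\varphi\tilde\xi_\varphi .
\]
Then \eqref{Fequiv} follows from \eqref{pyth} and \eqref{small}. Split the first two terms over the elements of $\cS$. Attach the term of each $\varphi$ to one of its simplices, chosen independently of $\cS$. This defines $F_T$.

Whether a simplex lies in $\tree(\cS)$, or in $\cS$, is determined by whether it and its parent lie in $B(\cS)$. Intersecting elements of $\cS$ are $(j_*+1)$-close. The functions $y|_T$ and $y_T$ are determined by $w$ and two layers of elements around $T$. If the supports of $\psi_T$ and $\varphi\in\Phi(\cS)$ overlap, then a simplex of $\varphi$ contains an element of $\cS$ that intersects $T$, and so $\gen T\ge\gen\varphi-j_*$. Hence $\tilde\beta_\varphi$ involves only simplices that are $C_m$-close to those of $\varphi$. The same holds for row $\varphi$ of $\tilde G$, and $\tilde\xi$ uses fewer than $n$ applications of $\tilde G$. This proves locality with $K$ depending on $n$ and $m$. On each element of $\cS$ the functions $\psi_T$, $I_\cS w$ and $\varphi$ are polynomials, so every integral that occurs is determined by the moments.

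\emph{Proof of 2).} If $w$ is a polynomial on every element of $\cS$ intersecting $T\in\cS$, then $y|_T=0$. An element on which $w$ is not a polynomial belongs to $B(\cT')$. After increasing $K$, it follows that every $T\in\cS$ with $y|_T\ne0$, and every simplex of a $\varphi$ with $\tilde\xi_\varphi\ne0$, is $K$-close to a member of $B(\cT')$. By \eqref{plusK} all these simplices lie in $\tree(\cT^\ast)$. In particular $\Psi\tilde\xi\in\V(\cS\wedge\cT^\ast)$.

Let $S$ be an element of $\cS\wedge\cT^\ast$ that is not in $\cS$. Then $S\in\cT^\ast$, and the elements of $\cS$ inside $S$ are not in $\tree(\cT^\ast)$. So $I_\cS w=w$ on $S$, which is a polynomial there. Thus $I_\cS w+\Psi\tilde\xi\in\V(\cS\wedge\cT^\ast)$. By \eqref{small}, its distance from $w$ is $\en{y-\Psi\tilde\xi}\le(1+\delta)\Delta$.
\end{proof}

\subsection{Dependence on the tolerance}\label{sub:cont}

The next lemma allows a small loss in the error to be exchanged for a small loss in cardinality.

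\begin{lemma}[Continuity of the optimal cardinality]\label{lem:cont}
For each $\varepsilon>0$ there is $\delta_\varepsilon\in(0,1)$ such that for all $f$ and $\tau$,
\[
N\big((1-\delta_\varepsilon)\tau\big)\le(1+\varepsilon)N(\tau)+C_\varepsilon L(\tau).
\]
\end{lemma}

\begin{proof}
Let $\cS^\circ$ attain $N(\tau)$ and put $\cS:=\cS^\circ\vee\cU_{j_1}$. Then $D_u(\cS)\le\tau$ and $E(\cS)\lesssim\tau$. Veeser's theorem~\cite{Ve16} states that for $\cR\in\T$,
\[
\en{u-P_\cR u}^2\simeq\sum_{T\in\cR}\min_{q\in\PP_p}\|\nabla(u-q)\|_{L_2(T)}^2 .
\]
For $\cR:=\cS^{+k}\wedge\cU_j$ with $j\ge j_1$, this and Theorem~\ref{thm:contr} give
\[
D_u(\cR)\lesssim E(\cS^{+k})+E(\cU_j)\lesssim\alpha^k\tau+\alpha^j\|f\| .
\]
Choose $k\lesssim1$ and $j\lesssim L(\tau)$ so that $D_u(\cR)\le\tau/2$. Then $\#\cR\lesssim N(\tau)$.

List the elements of $\cR$ in depth-first order, and split the list into $m$ consecutive groups of at most $\#\cR/m+1$ elements. Let $\cB_i$ consist of the $i$th group and all its ancestors. An ancestor either has all its leaves in the group, or lies above the first or the last member of the group. Hence $\#\cB_i\le2(\#\cR/m+1)+2j$. Put $\cS_i:=\cS\vee\cB_i^+$. We claim that, with a constant $C'\ge1$ independent of $m$,
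\begin{equation}\label{gains}
D_u(\cS)^2-D_u(\cS\vee\cR)^2\le C'\sum_{i=1}^m\big(D_u(\cS)^2-D_u(\cS_i)^2\big).
\end{equation}

Let $e:=u-P_\cS u$ and $\cS'\ge\cS$. In passing from $\cS$ to $\cS'$ the squared distance drops by $\en{P_{\cS'}e}^2$. By \eqref{frame} this is equivalent to the sum of $\ip e\varphi^2$ over $\Phi(\cS')\setminus\Phi(\cS)$. Each $\varphi\in\Phi(\cS\vee\cR)\setminus\Phi(\cS)$ has a simplex in $\tree(\cR)=\bigcup_i\cB_i$, and therefore belongs to some $\Phi(\cS_i)$. The squared oscillation drops by a sum of nonnegative numbers, one for each member of $B(\cS')\setminus B(\cS)$, and $B(\cR)\subset\bigcup_iB(\cS_i)$. This proves \eqref{gains}.

Consequently some $i$ satisfies
\[
D_u(\cS_i)^2\le\Big(1-\frac1{C'm}\Big)D_u(\cS)^2+\frac{\tau^2}{4C'm}\le\Big(1-\frac3{4C'm}\Big)\tau^2 .
\]
By Lemma~\ref{lem:qo} there is $j'$, depending only on $m$, with $E(\cS_i\vee\cU_{j'})^2\le(1-\frac1{2C'm})\tau^2$. This mesh has at most $N(\tau)+C(N(\tau)/m+L(\tau))+C_m$ elements. Choose $m\ge C/\varepsilon$.
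\end{proof}

\section{Complexity}\label{sec:complexity}

\subsection{Coarsening}\label{sub:coarsen}

We now minimize the number of elements subject to a bound on $F$. Shifting arguments usually fix all decisions on a thin separating set. That is not possible here, because prescribing a bisection also prescribes its ancestors, which may be far more numerous. We prescribe a separating bisection only when its parents have been chosen.

\begin{theorem}[Near-optimal coarsening]\label{thm:coarsen}
Let $\cT^\ast\in\T$, $M:=\#\cT^\ast$ and $t>0$, and let $1/\delta'$ be a positive integer. Let $F$ be as in Theorem~\ref{thm:loc}, with the moments and oscillations known on $\tree(\cT^\ast)$. Suppose that some $\cS^\circ\le\cT^\ast$ satisfies $(1+\delta)D_w(\cS^\circ)^2\le t$. Then $C_{\delta,\delta'}M$ operations suffice to compute $\cS\le\cT^\ast$ with
\[
F(\cS)\le(1+\delta')t,\qquad\#\cS\le\#\cS^\circ+2\delta'M\quad\text{for every such }\cS^\circ .
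\]
\end{theorem}

\begin{proof}
In this proof, ``bounded'' means bounded by $C_{\delta,\delta'}$. By Lemma~\ref{lem:patch} we identify meshes with closed sets $X$ of patches. Let $X^\ast$ correspond to $\cT^\ast$, and put $n(X):=\sum_{\pi\in X}\#\pi$. The mesh $X$ has $\#\cT_0+n(X)$ elements. The \emph{level} of a patch or simplex of generation $j$ is $\lfloor j/d\rfloor$. Choose $R\ge R_0$ so that $|x_\pi-x_{\pi'}|\le Rh_\pi$ whenever $\pi$ and $\pi'$ contain $K$-close simplices.

\emph{Step 1: Walls.} We use deterministic diagonal shifts as in~\cite{Ch98}. Let $m\ge d/\delta'$ be odd and put $H:=3mR$. For a shift $i\in\{0,\dots,m-1\}$, the \emph{cubes of level} $\ell\ge0$ are
\[
\tfrac imH(1,\dots,1)+H2^{-\ell}\big(\mathbf k+[0,1)^d\big),\qquad\mathbf k\in\mathbb Z^d .
\]
Each cube of level $\ell\ge1$ lies in a parent cube of level $\ell-1$. A patch $\pi\in X^\ast$ of level $\ell$ is a \emph{wall patch} if $x_\pi$ is within $Rh_\pi$ of the boundary of a cube of level $\ell$.

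The distance $Rh_\pi$ is at most $1/(3m)$ times the side of such a cube. As $i$ varies, $2^\ell i$ runs through all residues modulo $m$. So each coordinate of $x_\pi$ makes $\pi$ a wall patch for at most one shift. By averaging, there is a shift for which the wall patches contain at most $dM/m\le\delta'M$ simplices. We find it by trying all shifts, and fix it.

Call a closed set $X\subset X^\ast$ \emph{saturated} if it contains every wall patch whose parents all lie in $X$. Starting from $\cS^\circ$ and adding such patches in order of generation, we obtain a saturated set $X^\circ$. Only wall patches are added, and $D_w$ does not increase. By \eqref{Fequiv},
\begin{equation}\label{hull}
F(X^\circ)\le t,\qquad\#\cT_0+n(X^\circ)\le\#\cS^\circ+\delta'M .
\end{equation}

\emph{Step 2: A tree of states.} Call a cube $Q$ of level $\ell$ \emph{active} if it is within $R2^{2K-\ell}$ of some $T\in\tree(\cT^\ast)$ of level at least $\ell-2K$. Parents of active cubes are active. Replacing $T$ by an ancestor, we may take its level to be $\max(\ell-2K,0)$. So there are at most $C_{\delta,\delta'}M$ active cubes. With an artificial root above level zero, they form a tree of bounded degree. For an active cube $Q$ of level $\ell$ put
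\[
\cN(Q):=\{\pi\in X^\ast:\ \ell-2K\le\operatorname{level}\pi\le\ell,\ \ \dist(x_\pi,Q)\le Rh_\pi\}.
\]
These sets have bounded size. They and the tree can be built level by level, with bounded work per cube.

A \emph{state} of $Q$ is a subset $Y\subset\cN(Q)$ obeying two rules for each $\pi\in\cN(Q)$ of level exactly $\ell$:
\begin{enumerate}
\item[(a)] if $\pi\in Y$, then all parents of $\pi$ are in $Y$;
\item[(b)] if $\pi$ is a wall patch and all its parents are in $Y$, then $\pi\in Y$.
\end{enumerate}
By \eqref{cone}, the parents of such a $\pi$ belong to $\cN(Q)$. A family of states $(Y_Q)$ is \emph{compatible} if the states of each cube and its parent agree on the patches common to both.

We claim that $X\mapsto(X\cap\cN(Q))_Q$ is a bijection from saturated sets to compatible families. Saturated sets clearly give compatible families. Each $\pi\in X^\ast$ lies in $\cN(Q)$ for the cube of its own level containing $x_\pi$, and this cube is active. So the map is injective. For surjectivity it suffices to show that all states of a compatible family agree on each patch $\pi$, since (a) and (b) then say that their union is saturated.

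We use induction on the generation of $\pi$. If $\pi\in\cN(Q)$ has lower level than $Q$, then $\pi$ also lies in the set $\cN$ of the parent of $Q$. By compatibility we therefore need only compare distinct cubes $Q,Q'$ of the same level as $\pi$, with $\pi\in\cN(Q)\cap\cN(Q')$. The point $x_\pi$ is outside one of them and within $Rh_\pi$ of it, so $\pi$ is a wall patch. By (a) and (b), each of $Y_Q$ and $Y_{Q'}$ contains $\pi$ exactly when it contains all parents of $\pi$. The two states agree on those parents by induction, vacuously so in generation zero. This proves the claim.

Assign the number $\#\pi$ to the cube of the level of $\pi$ containing $x_\pi$. For $T\in\tree(\cT^\ast)$, assign $F_T$ to the cube $Q$ of level $\operatorname{level}T+K$ containing the midpoint of the refinement edge of $T$. This cube is active. By the choice of $R$, every patch of $X^\ast$ on which $F_T$ depends lies in $\cN(Q)$. Thus $n(X)$ and $F(X)$ are sums over active cubes of functions of single states. Their values on states that occur in no compatible family are irrelevant.

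\emph{Step 3: The constraint.} We interpolate between two Lagrangian minimizers, a device familiar from~\cite{RG96}. Delete a bounded number of edges of the tree so that each remaining piece contributes at most $\delta'M$ to $n(X^\ast)$. Since the degrees and the contributions of single cubes are bounded, this is possible unless $M$ is bounded. In that case we examine all meshes.

There are boundedly many compatible choices of states at the ends of the deleted edges. Once such a choice is fixed, the pieces are independent. For each choice, each piece, and each $\lambda\in\{0,\delta',2\delta',\dots,1/\delta'\}$, minimize the contribution of the piece to
\[
F(X)/t+\lambda\,n(X)/M
\]
by dynamic programming from the leaves upward, discarding infeasible choices. This takes bounded work per cube. Form all candidates that use one of these minimizers on each piece, with a common choice of end states. Their number is bounded. Among those with $F\le(1+\delta')t$, return one with least $n$.

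By \eqref{hull}, it remains to find a candidate for which both
\[
\sigma(X):=F(X)/t-1\qquad\text{and}\qquad\nu(X):=\big(n(X)-n(X^\circ)\big)/M
\]
are at most $\delta'$. Use the end states of $X^\circ$, and let $X_\lambda$ be the candidate that uses the same $\lambda$ on all pieces. Comparison with $X^\circ$ gives $\sigma(X_\lambda)+\lambda\nu(X_\lambda)\le0$. Since $F\ge0$, we have $\nu(X_{1/\delta'})\le\delta'$. Let $\lambda$ be the first value with $\nu(X_\lambda)\le\delta'$. If $\lambda=0$, then $\sigma(X_0)\le0$ and we are done.

Otherwise pass from $X_{\lambda-\delta'}$ to $X_\lambda$ one piece at a time. On each piece, $X_{\lambda-\delta'}$ misses the minimum for $\lambda$ by at most $\delta'/M$ times its contribution to $n$. Hence all intermediate candidates satisfy $\sigma+\lambda\nu\le\delta'$. The value of $\nu$ starts above $\delta'$ and changes by at most $\delta'$ in each step. The first candidate with $\nu\le\delta'$ therefore has $\nu>0$, and so $\sigma\le\delta'$.
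\end{proof}

\subsection{Optimality of the adaptive algorithm}

\begin{theorem}[Instance optimality with constants close to one]\label{thm:loop}
For each $\delta\in(0,1/11]$ the parameters in \S\ref{sub:alg} can be chosen so that, for all $f$, $\tau$ and $1\le i\le J$,
\begin{equation}\label{invariant}
E(\cT_i)\le(1+\delta)^7\tau_i,\qquad\#\cT_i\le\frac{N(\tau_i)+\#\cU_{j_0}}{1-\delta}.
\end{equation}
Step $i\ge2$ of the loop \eqref{loop} takes at most $C_\delta N(\tau_{i-1})$ operations.
\end{theorem}

\begin{proof}
Choose $j_0\ge j_1$ with $\Lambda_{j_0}\le1+\delta$. By Theorem~\ref{thm:contr}, choose $k$ so that $E(\cS^{+k})\le\delta E(\cS)/8$ for all $\cS\ge\cU_{j_0}$. Take $K$ from Theorem~\ref{thm:loc}. Since $\#\cT^\ast\le C^{k+K}\#\cT_{i-1}$, we can fix $\delta'\le\delta$, with $1/\delta'$ an integer, so that $2\delta'\#\cT^\ast\le\delta\#\cT_{i-1}$.

We prove \eqref{invariant} by induction, together with $\en{u-v_i}\lesssim\tau_i$. All three bounds hold for $i=1$. Let $i\ge2$. As $(1+\delta)^7\le2$, we have $E(\cT_{i-1})\le4\tau_i$ and $E(\cT')\le\delta\tau_i/2$. A number of steps of \eqref{solver} depending only on $\delta$ gives $\en{u_{\cT'}-w}\le\delta\tau_i/2$. Thus
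\[
\en{u-w}\le\delta\tau_i,\qquad\kappa\osc(\cT^\ast)\le\delta\tau_i .
\]

Let $\hat\cS$ attain $N(\tau_i)$, and put $\cS^\circ:=\hat\cS\wedge\cT^\ast$. Then $D_w(\hat\cS)\le(1+\delta)\tau_i$ and $\osc(\cS^\circ)^2\le\osc(\hat\cS)^2+\osc(\cT^\ast)^2$. By \eqref{trunc},
\[
D_w(\cS^\circ)\le(1+\delta)D_w(\hat\cS)+\delta\tau_i\le(1+\delta)^3\tau_i .
\]
So Theorem~\ref{thm:coarsen} applies with $t=(1+\delta)^7\tau_i^2$. By \eqref{Fequiv}, its output satisfies
\[
D_w(\cS)^2\le(1+\delta)^9\tau_i^2,\qquad\#\cS\le N(\tau_i)+\delta\#\cT_{i-1}.
\]
Lemma~\ref{lem:qo} now yields
\[
E(\cT_i)\le(1+\delta)D_u(\cT_i)\le(1+\delta)\big(D_w(\cS)+\delta\tau_i\big)\le(1+\delta)^7\tau_i .
\]
The bound on $\#\cT_i\le\#\cS+\#\cU_{j_0}$ follows from the induction hypothesis and $N(\tau_{i-1})\le N(\tau_i)$. By \eqref{interp}, $\en{u-v_i}\le\delta\tau_i+CD_w(\cS)\lesssim\tau_i$, with a constant independent of the previous steps. Each procedure takes at most $C_\delta\#\cT_{i-1}\le C_\delta N(\tau_{i-1})$ operations.
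\end{proof}

In particular, every mesh with fewer than $(1-\delta)\#\cT_i-\#\cU_{j_0}$ elements has total error larger than $(1+\delta)^{-7}E(\cT_i)$. We can now prove the main result.

\begin{theorem}[Mesh optimization]\label{thm:main}
For each $\varepsilon>0$ there is an algorithm which, given $f\in L_2(\Omega)$ and $\tau>0$, returns $\cT\in\T$ with
\[
E(\cT)\le\tau,\qquad\#\cT\le(1+\varepsilon)N(\tau)+C_\varepsilon L(\tau).
\]
The number of operations is at most
\begin{equation}\label{work}
C_\varepsilon\Big(N(\tau)+\sum_{i\ge1,\ 2^i\tau\le\|f\|}N(2^i\tau)\Big).
\end{equation}
This is at most $C_\varepsilon N(\tau)L(\tau)$, and it is $O(\tau^{-1/s})$ as $\tau\to0$ whenever $N(\tau)=O(\tau^{-1/s})$.
\end{theorem}

\begin{proof}
Take $\delta_{\varepsilon/2}$ from Lemma~\ref{lem:cont}. Choose $\delta\le1/11$ with
\[
(1+\delta)^{-7}\ge1-\delta_{\varepsilon/2},\qquad 1+\varepsilon/2\le(1-\delta)(1+\varepsilon).
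\]
Run the loop with tolerance $\tau':=(1+\delta)^{-7}\tau$. The error and cardinality bounds follow from Theorem~\ref{thm:loop} and Lemma~\ref{lem:cont}. The work is at most $C_\varepsilon(1+\sum_{i=1}^{J-1}N(2^i\tau'))$. Since $\tau'\ge\tau/2$, we have $N(2^i\tau')\le N(2^{i-1}\tau)$. Boundedly many of these terms are missing from \eqref{work}, and each is at most $N(\tau)$.
\end{proof}

A fixed number of further steps of \eqref{solver}, on $\cT$ and starting from $v_J$, approximates $u_\cT$ to within $\varepsilon\tau$ in $C_\varepsilon\#\cT$ operations.

\subsection{Energy error and goal functionals}

Let $N_0(\tau):=\min\{\#\cS:\ \cS\in\T,\ \en{u-u_\cS}\le\tau\}$ be the optimal cardinality for the energy error alone.

\begin{corollary}[Energy error]\label{cor:energy}
Suppose that $\osc(\cU_j)=o(h_j^p)$, and that on some ball $u$ belongs to $H^{p+1}$ but not to $\PP_p$. Then the mesh $\cT=\cT(\tau)$ of Theorem~\ref{thm:main} satisfies $\en{u-u_\cT}\le\tau$ and
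\[
\limsup_{\tau\to0}\frac{\#\cT(\tau)}{N_0(\tau)}\le1+\varepsilon .
\]
For $p=1$ the hypotheses hold for every $f\in L_2(\Omega)$ with $u\notin\V(\cT_0)$.
\end{corollary}

\begin{proof}
Constants in this proof may depend on $u$. We first show $N_0(\tau)\gtrsim\tau^{-d/p}$. Let $\rho$ be a derivative of $u$ of order $p+1$ that is nonzero in $L_2$ of the ball. Let $\phi_T$ be the $p$th power of the product of the barycentric coordinates of $T$. By the theorems of Lebesgue and Egorov, there is a set $Z$ of positive measure such that $|\int_T\rho\phi_T|\gtrsim|T|$ for all sufficiently small $T\in\fF$ meeting $Z$. Integrating by parts $p$ times gives
\[
\|\nabla(u-q)\|_{L_2(T)}^2\gtrsim h_T^{2p}|T|\qquad\text{for all }q\in\PP_p .
\]
This extends to the finitely many larger simplices meeting $Z$, since each contains a small one. If $h$ is the meshsize function of $\cS$, then $\int_Zh^{-d}\le\#\cS$. Jensen's inequality gives $\en{u-u_\cS}^2\gtrsim\int_Zh^{2p}\gtrsim(\#\cS)^{-2p/d}$, as required.

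Choose $j=j(\tau)\to\infty$ with $\osc(\cU_j)=o(\tau)$ and $\#\cU_j=o(\tau^{-d/p})$. Overlay $\cU_j$ with a mesh attaining $N_0(\tau)$. By Lemma~\ref{lem:qo}, the result has total error at most $(1+o(1))\tau$, and it has $(1+o(1))N_0(\tau)$ elements. As $L(\tau)=o(N_0(\tau))$, Lemma~\ref{lem:cont} gives $N(\tau)/N_0(\tau)\to1$, and Theorem~\ref{thm:main} applies.

For $p=1$, $\osc(\cU_j)=o(h_j)$ holds for all $f\in L_2(\Omega)$, and $u$ is locally in $H^2$ in the interior of each element of $\cT_0$.
\end{proof}

Finally, let $g\in L_2(\Omega)$ define the goal functional $g(v)=\int_\Omega gv$. Let $z$ solve the dual problem, which has data $(A,-b,c,g)$, and let $E^\ast$ be its total error. As in~\cite{HP16}, the identity $g(u)-g(u_\cS)=a(u-u_\cS,z-z_\cS)$ and \eqref{dual} give
\[
|g(u)-g(u_\cS)|\le(1+C\vartheta_j)\,E(\cS)E^\ast(\cS)\qquad\text{for }\cS\ge\cU_j .
\]
The natural benchmark is therefore $N_g(\tau):=\min\{\#\cS:\ \cS\in\T,\ E(\cS)E^\ast(\cS)\le\tau\}$.

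\begin{corollary}[Goal functionals]\label{cor:goal}
Let $\varepsilon>0$ and $L:=\log(2+\|f\|\|g\|/\tau)$. In at most $C_\varepsilon N_g(\tau)L^5$ operations one can compute $\cT\in\T$ with
\[
E(\cT)E^\ast(\cT)\le\tau,\qquad\#\cT\le(1+\varepsilon)^2N_g(\tau)+C_\varepsilon L .
\]
\end{corollary}

\begin{proof}
Let $\bar E\simeq\|f\|$ and $\bar E^\ast\simeq\|g\|$ bound $E$ and $E^\ast$ on all meshes. We may assume $\tau<\bar E\bar E^\ast$. For $\theta>0$ the pair $(\theta u,z/\theta)$ solves a decoupled system on a common mesh, with squared total error
\[
\theta^2E^2+\theta^{-2}(E^\ast)^2\ge2EE^\ast .
\]
The preceding proofs apply to this system by summing over the two components, with constants independent of $\theta$. Let $N_\theta$ be its optimal cardinality.

For a mesh attaining $N_g(\tau)$, choose $x\in[E,\bar E]$ and $y\in[E^\ast,\bar E^\ast]$ with $xy=\tau$. For $\theta^2=y/x$, which lies in $[\tau/\bar E^2,(\bar E^\ast)^2/\tau]$, the pair has total error at most $\sqrt{2\tau}$. Cover this range of $\theta$ by a geometric sequence of ratio $1+\delta_\varepsilon$, with at most $C_\varepsilon L$ members. For each member, the norm of the data divided by $\sqrt\tau$ is $\lesssim\|f\|\|g\|/\tau$. One member satisfies $N_\theta((1+\delta_\varepsilon)\sqrt{2\tau})\le N_g(\tau)$, and then Lemma~\ref{lem:cont} gives
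\[
N_\theta(\sqrt{2\tau})\le(1+\varepsilon)N_g(\tau)+C_\varepsilon L .
\]

Run the algorithm of Theorem~\ref{thm:main} with tolerance $\sqrt{2\tau}$ for all members, interleaving their operations. Every output satisfies $EE^\ast\le\tau$. The member just found gives the asserted cardinality within $C_\varepsilon N_g(\tau)L^2$ operations of its own. The first run to finish thus returns a mesh whose size $n$ lies between $N_g(\tau)$ and $C_\varepsilon N_g(\tau)L^2$. Stop each run after $C_\varepsilon nL^2$ operations, and return the smallest mesh obtained.
\end{proof}

\section{Conclusion}\label{sec:conc}

In this article we showed that the mesh optimization problem \eqref{defN} admits an approximation scheme whose work is of optimal order on the algebraic approximation classes. Quasi-orthogonality and contraction, in the form used by Holst and Pollock~\cite{HP16}, reduced the nonsymmetric problem to the best approximation of a computed function, with an arbitrarily small loss. Quasi-orthogonality between generations turned the best approximation error into a sum of local terms. Conditional refinement along shifted grids made it possible to minimize that sum over conforming meshes. Thus neither the global nature of the Galerkin error nor mesh closure forces a fixed loss in the optimality constants.

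The result concerns what can be computed, and we do not propose the algorithm for practical use. Its parameters depend on constants that we have not evaluated, and the number of states in the dynamic program grows very rapidly as $\varepsilon\to0$. We make no claim that D\"orfler or maximum marking attains constants close to one. It remains open whether the work can be made polynomial in $1/\varepsilon$, whether the additive logarithm in Theorem~\ref{thm:main} can be removed, and whether a similar result holds when the comparison class contains all shape regular triangulations.

\section{Appendix}

{\bf Multilevel splitting.} Splittings of the following type are well known; see~\cite{Os94,CNX12}. We give a proof for the system $\Phi(\cS)$. It uses the classical estimate for uniform refinements~\cite{Os94},
\begin{equation}\label{oswald}
\sum_{j\ge0}h_j^{-2}\min_{\chi\in\V(\cU_j)}\|v-\chi\|^2\lesssim\|\nabla v\|^2,\qquad v\in H_0^1(\Omega).
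\end{equation}

\begin{lemma}[Stable splitting]\label{lem:split}
Every $v\in\V(\cS)$ can be written as $v=\sum_{\varphi\in\Phi(\cS)}\xi_\varphi\varphi$ with $|\xi|\lesssim\en v$.
\end{lemma}

\begin{proof}
Put $\cS_j:=\cS\wedge\cU_j$. For each interior Lagrange node of $\cS_j$ choose an element of $\cS_j$ containing it, taking one from $\cS_j\cap\cS$ whenever possible. Define $J_j:L_2(\Omega)\to\V(\cS_j)$ by assigning to the node the value of the $L_2$ projection onto $\PP_p$ on the chosen element. The operator $J_j$ is locally stable in $L_2$, and $J_jv=v$ on each element of $\cS_j\cap\cS$. With $v^{(0)}:=J_0v$ and $v^{(j)}:=J_jv-J_{j-1}v$ we obtain a finite sum $v=\sum_jv^{(j)}$.

Let $j\ge1$. An element of $\cS_j$ of generation less than $j$ belongs to both $\cS$ and $\cS_{j-1}$, so $v^{(j)}$ vanishes on it. Every node at which $v^{(j)}\ne0$ is therefore surrounded by elements of $\cS_j$ of generation $j$. Hence $v^{(j)}$ is a combination of the members of $\Phi_j$ that lie in $\Phi(\cS)$.

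Let $T\in\cS_j$ have generation $j$, and let $\chi\in\V(\cU_{j'})$ with $j':=\max(j-1-j_*,0)$. Then $\chi$ is a polynomial on each element of $\cS_j$ intersecting $T$, and on each element of $\cS_{j-1}$ intersecting the parent of $T$. So $J_j\chi=J_{j-1}\chi=\chi$ on $T$. Local stability gives $\|v^{(j)}\|\lesssim\|v-\chi\|$. Together with $\|v^{(0)}\|\lesssim\|v\|$ and \eqref{oswald}, this yields
\[
|\xi|^2\simeq\sum_jh_j^{-2}\|v^{(j)}\|^2\lesssim\en v^2 .\qedhere
\]
\end{proof}

\end{document}
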